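# Random walk on uniform planar maps converges to Liouville Brownian motion

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that simple random walk on a uniform planar map with $n$ edges, run at exactly $n$ steps per unit time, converges to Liouville Brownian motion on the Brownian sphere. The convergence is quenched and uniform in the starting vertex. The rescaled spectrum converges, and the square-tiling embedding converges to the $\sqrt{8/3}$-Liouville quantum gravity sphere. The proof applies the rigidity argument of Miller and Tian to limits of discrete Dirichlet energies.

## 1. Introduction

Let $M_n$ be a uniform rooted planar map with $n$ edges, loops and multiple edges allowed. Simple random walk $X$ leaves each vertex along a uniformly chosen half-edge. Let $P_n$ be its transition matrix and $\pi_n(v)=\deg(v)/2n$ its stationary law.

Let $\mathbb S$ be the Riemann sphere. Let $h$ be the field of a unit-area $\sqrt{8/3}$-Liouville quantum gravity (LQG) sphere, with metric $D$ and area measure $\mu$, embedded so that $0,1,\infty$ are independent samples from $\mu$. Then $(\mathbb S,D,\mu)$ is the Brownian sphere [MS]. Put $\mathcal D(f)=\int|\nabla f|^2$. *Liouville Brownian motion* (LBM) is the diffusion with Dirichlet form $\frac12\mathcal D$ on $L^2(\mu)$ [B, GRV]. Write $\mathbf P_z$ for its law started at $z$, and $0=\Lambda_0\le\Lambda_1\le\cdots$ for the eigenvalues of its form.

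Known results give a coupling, recalled in §2, and maps $\varphi_n:V(M_n)\to\mathbb S$ such that, in probability,
$$\max_{x,y}\Big|\big(\tfrac9{8n}\big)^{1/4}d_{M_n}(x,y)-D(\varphi_n(x),\varphi_n(y))\Big|\to0,\qquad(\varphi_n)_*\pi_n\to\mu .$$

**Theorem.** *In this coupling the following convergences hold in probability.*

1. **Random walk.** *Given the map, the Prokhorov distance between the law of $(\varphi_n(X_{\lfloor nt\rfloor}))_{t\ge0}$ started at $v$ and $\mathbf P_{\varphi_n(v)}$ tends to $0$, uniformly in $v$. Paths carry the Skorokhod topology.*
2. **Spectrum.** *If $\lambda_0^n\le\lambda_1^n\le\cdots$ are the eigenvalues of $I-P_n$, then $n\lambda_k^n\to\Lambda_k$ for every $k$.*
3. **Square tiling.** *Let $x_n,w_n,y_n$ be vertices whose images tend to $0,1,\infty$. Let $g_n$ be the voltage of the unit current from $y_n$ to $x_n$. Let $\theta_n$ be its $\mathbb R/\mathbb Z$-valued conjugate on faces, evaluated at a vertex through any incident face. Normalize both to vanish at $w_n$. Up to complex conjugation, the spherical distance between $e^{2\pi(g_n+i\theta_n)}$ and $\varphi_n$ tends to $0$ uniformly.*

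### Previous results

Metric convergence is due to Le Gall [LG3] and Miermont [Mi] for quadrangulations, and to Bettinelli, Jacob and Miermont [BJM] for $M_n$.

For the walk on uniform maps, known results include recurrence of local limits [GN]. On the uniform infinite triangulation, the spectral dimension is $2$ and the displacement exponent is $1/4$ [Lee, GM1, GH].

Invariance principles were first proved for graphs built from the continuum surface [GMS]. For mated-CRT maps, Berestycki and Gwynne [BG] obtained LBM, and [BGS] treats the square tiling. Holden and Sun [HS] proved convergence of uniform triangulations under the Cardy embedding, which is defined through percolation.

The strongest result we know for the walk on a combinatorial model is Holden's [H]. For spanning-tree-weighted maps, she proves convergence of the Tutte embedding, and of the walk *modulo time parametrization*. She lists the time parametrization, spectral properties and square tilings as further problems. She also notes that maps without a mating-of-trees encoding by an i.i.d. walk need new ideas. Circle packing and uniformization of tree-weighted maps are treated in [HY]. The preprint [CP] concerns circle packings of uniform simple triangulations; we have not been able to consult its text.

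To our knowledge, all three parts of the theorem are new, and part 1 is new even modulo time parametrization.

### Method

Miller and Tian [MT] prove quasisymmetric rigidity of the Brownian sphere in two steps. First, independence across metric bands gives good scales around *every* point, which forces quasiconformality by the Heinonen–Koskela criterion [HK]. Second, they examine the derivative at a Lebesgue-typical point.

We apply these two steps to an energy. We normalize the discrete energy by a quantile of band capacities, which might a priori diverge. Good scales (§3) bound every limit energy by a multiple of $\mathcal D$ (§4). At a typical point, its coefficient matrix is a deterministic scalar (§5). Planar duality, as in the Keller–Dykhne formula, then shows that the normalization is bounded and that the scalar is $1$ (§6).

Throughout, $B(z,r)$ is a spherical cap, and constants $C$ may change from line to line.

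## 2. Setting and cited results

A *labelled tree* $T$ is a rooted plane tree with integer labels $\ell$ that vanish at the root $x_0$ and change by at most $1$ along edges. It has $|T|$ edges and contour sequence $v_0,\dots,v_{2|T|}$.

Add a vertex $x_*$ with label $\ell_*=\min\ell-1$. Join each corner to its *successor*: the next corner in cyclic order whose label is smaller by one, or $x_*$ if there is none. This is the Cori–Vauquelin–Schaeffer quadrangulation $Q=Q(T)$. Its graph distance satisfies $d(x_*,v)=\ell(v)-\ell_*$. Each face contains one edge of $T$. The vertices of that face are the endpoints of the edge and successors of adjacent corners, by a rule depending only on the labels of the edge.

Let $T_n$ be uniform with $n$ edges, and orient the edge drawn from the first corner by a fair coin. Then $Q_n=Q(T_n)$ is a uniform rooted quadrangulation with a uniform vertex $x_*$.

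Colour vertices by the parity of their labels. The diagonals of colour $c\in\{0,1\}$ form a planar map $G^c$, and $G^0,G^1$ are dual. By Tutte's bijection, the one containing the tail of the root edge is $M_n$. Degrees in $G^c$ and $Q$ agree.

We index the edges of both maps by the faces $e$ of $Q$, and write $E^c(u)=\sum_e(\nabla_eu)^2$, with differences taken along $G^c$. We omit $c$ when it is clear. For disjoint $A,B\subset V(Q)$, let $\operatorname{Cap}(A,B)$ be the minimum of $E^0(u)+E^1(u)$ over $u$ with $u|_A=1$ and $u|_B=0$.

We use the following results.

**(A) Convergence** [LG3, Mi, LGM, Le]. The rescaled height and label functions $\omega_n$ of $T_n$ converge in law to the Brownian snake $\omega=(\mathbf e,Z)$. This holds uniformly, and jointly with the convergence of $(9/8n)^{1/4}d(v_{\lfloor2ns\rfloor},v_{\lfloor2nt\rfloor})$ to the Brownian sphere pseudometric. For every $\beta\ge1$,
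$$\mathbb E|\ell(v_i)-\ell(v_j)|^\beta\le C_\beta|i-j|^{\beta/4},\qquad d(v_i,v_j)\le2+2\operatorname{osc}_{[i,j]}\ell. \tag{1}$$
By Lehéricy's theorem, $n^{-1/4}\max_{V(M_n)^2}|d_{M_n}-d|\to0$ in probability.

**(B) The two trees** [LG1, LG2, LGP]. Each of $\mathbf e,Z$ codes a real tree as a quotient of the time circle. The projection $p$ to the Brownian sphere identifies two times exactly when one of these trees does. No time is nontrivially identified in both trees, and almost every time is identified in neither. Let $t_*$ minimize $Z$ and write $x_*=p(t_*)$. Then $D(x_*,p(t))=Z_t-Z_{t_*}$. The geodesics to $x_*$ are exactly the images $\gamma_t$ of the arcs from $t$ to $t_*$ in the tree of $Z$.

**(C) LQG.** By [MS], we can realize $p$ as a map onto $(\mathbb S,D,\mu)$. We also use these facts.

- The internal metric and the measure are local functions of $h$, and commute with translations and rotations [GM2].
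- On small discs avoiding $0,1,\infty$, the law of $h$ is absolutely continuous with respect to that of a Gaussian free field (GFF). This follows from the description in [AHS]. The random additive constant there has a conditional density, because it is strictly monotone and smooth in a Gaussian coordinate supported elsewhere.
- For a GFF and fixed $z$, almost surely each neighbourhood $U$ of $z$ contains a neighbourhood $U'$ of $z$ and a point $z_0\notin U'$ such that all geodesics from $U'$ to $U^c$ pass through $z_0$ [GPS, Theorem 1.2].
- LBM is a Feller diffusion on $\mathbb S$ with discrete spectrum, and smooth functions are a core for its form [GRV, AKKM].

**(D) Good bands** [MT, Lemma 3.7(ii), with Borel–Cantelli and scaling]. Let $B^\bullet(z,t)$ be the metric ball with its holes filled. For $\lambda,b\in(0,1)$ there is $M$ with the following property. Almost surely, for each compact subset of a $\sqrt{8/3}$-quantum cone, all large $N$ and all $z$ in that subset, at least $bN$ of the bands $B^\bullet(z,\lambda^j)\setminus B^\bullet(z,\lambda^{j+1})$ with $N\le j\le2N$ have conformal modulus in $[1/M,M]$.

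**The coupling.** Make the convergence in (A) almost sure, and sample $(p,h)$ given $\omega$ independently of the trees. Set $\varphi_n(v)=p(i/2n)$, where $i$ is the first contour visit to $v$, and $\varphi_n(x_*)=p(t_*)$.

**Lemma 1.** *There is a constant $K$ such that almost surely, for all large $N$ and all $z\in\mathbb S$, at least $N/20$ integers $j\in[N/2,N]$ satisfy, for some $\rho$,*
$$B(z,\rho)\subset B^\bullet(z,8^{-j-2}),\qquad B^\bullet(z,8^{-j+1})\subset B(z,K\rho).$$

*Proof.* Work first in the cone. Let $t_0<t_1<t_2<t_3$ be $8^{-j-3},8^{-j-2},8^{-j+1},8^{-j+2}$. Apply (D) with $\lambda=8^{-1}$ and with $\lambda=8^{-5}$, taking $b$ close to $1$. For at least $N/20$ indices $j$, the bands $(t_0,t_1)$ and $(t_2,t_3)$ have modulus at least $1/M$, and the band $(t_0,t_3)$ has modulus at most $M$.

Let $r^-(t)$ and $r^+(t)$ be the inner and outer Euclidean radii of $B^\bullet(z,t)$ about $z$. Teichmüller's estimate [MT, Lemma 3.6] says that a band $(s,t)$ of modulus $m$ satisfies $16e^{-\pi/(2m)}\le r^-(t)/r^+(s)\le e^{2\pi m}$. Hence
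$$r^+(t_2)\le Cr^-(t_3)\le C'r^+(t_0)\le C''r^-(t_1).$$

The conclusion is local, so it transfers to $h$ away from $0,1,\infty$. To cover these points, resample the three marked points. This changes coordinates by a Möbius map, which at small scales at most doubles $K$. ∎

## 3. Good scales in the discrete map

Let $\Pi$ be the Galton–Watson law giving weight $\frac12 12^{-|T|}$ to each labelled tree. Then $\Pi(|T|=n)\asymp n^{-3/2}$. With $\zeta=1-w^2$ and $\sinh^2\theta=3w/(2-2w)$, the formula of [BDG] reads
$$f_r(w):=\Pi[\zeta^{|T|};\min\ell>-r]=\frac1{1+w}\Big(1-\frac{\sinh\theta\,\sinh2\theta}{\sinh((r+1)\theta)\sinh((r+2)\theta)}\Big). \tag{2}$$
In particular, $\alpha(r):=\Pi(\min\ell>-r)=1-\frac2{(r+1)(r+2)}$.

For $k<0$, a *$k$-subtree* is the descendant tree of a vertex that is the first on its ancestral line to have label $k$. Given the tree cut at these vertices, the $k$-subtrees are independent shifted samples of $\Pi$. So the generating function $F_R$ of the number $Y_R$ of $(-R)$-subtrees satisfies
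$$F_R(\alpha(r))=\alpha(R+r)\qquad(r=0,1,2,\dots). \tag{3}$$

Let $m(v)$ be the least label on the ancestral line of $v$, and put $m(x_*)=\ell_*$. The tree path from a corner to its successor is visited by the contour between them. Hence $m(v')\ge\min(m(v),\ell(v'))$ for neighbours $v,v'$ in $Q$, and $m$ is $1$-Lipschitz on $Q$.

Define the *hull* $H_y(x,r)$ as the set of vertices that cannot be joined to $y$ by a $Q$-path staying at distance greater than $r$ from $x$. The ends of a tree edge are adjacent in $Q$ or have a common successor. Together with the preceding inequality, this gives
$$\{m\le\ell_*+r\}\subset H_{x_0}(x_*,r)\subset\{m\le\ell_*+r+1\}. \tag{4}$$

Let $s\ge64$ be a power of $8$, and let $R>8s$. Let $\nu_s$ be the number of $(-R+8s)$-subtrees that reach label $-R+4s$, and put
$$\mathcal C_s=\operatorname{Cap}(\{m\le-R+2s\},\{m\ge-R+3s\}).$$
Only faces on which $m\in[-R+2s-2,-R+3s+2]$ contribute. The successors of their corners lie in the $\nu_s$ subtrees just counted, or equal $x_*$, and have $m>-R+s$. Thus $\mathcal C_s$ is determined by these subtrees, taken in contour order and cut at label $-R+s$.

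In particular, given the tree cut at $-R+8s$ and given $\nu_s=k$, the law of $\mathcal C_s$ depends only on $(s,k)$. Fix $k_0$ and $\varepsilon_0>0$ with $1.1^{-k_0/200}\le8^{-10}$ and $2\varepsilon_0^{1/200}\le8^{-10}$. Define the quantile
$$q(s)=\min\{q\ge1:\ \Pi(\mathcal C_s>q\mid\nu_s=k)\le\varepsilon_0\text{ for all }k\le k_0\}.$$
Let $s_0$ be the power of $8$ in $(n^{1/4}/8,n^{1/4}]$, and put $s_j=8^{-j}s_0$.

**Proposition 2.** *For each $\eta>0$ there is a tight sequence $N_n(\eta)$ such that the following hold in $Q_n$ whenever $N\ge N_n(\eta)$, $s_N\ge64$ and $d(x,y)\ge\eta n^{1/4}$.*

*(a) All but at most $N/100$ integers $j\in[N/2,N]$ satisfy $\operatorname{Cap}(H_y(x,s_j),H_y(x,4s_j)^c)\le q(s_j)$.*

*(b) The total degree of $H_y(x,s_N)$ is at most $n8^{-6N/5}$.*

*Proof.* **Step 1: bands.** Call $j\in[N/2,N]$ *bad* if $\mathcal C_{s_j}>q(s_j)$. We claim that for $R\ge16s_{\lceil N/2\rceil}$,
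$$\Pi(\min\ell>-R,\ \text{more than }N/100\text{ indices are bad})\le CR^{-2}8^{-10N}. \tag{5}$$
The tree must reach label $-R+8s_{\lceil N/2\rceil}$, which has probability at most $CR^{-2}$. Condition on the tree cut there. By successive conditioning, the probability of at least $N/200$ bad indices with $\nu_{s_j}\le k_0$ is at most $2^N\varepsilon_0^{N/200}$.

Otherwise $\sum_j\nu_{s_j}\ge k_0N/200$. Consider one $(-R+8s)$-subtree, with $s$ among our scales. Let $S$ be its contribution to $\sum_{s_j\le s}\nu_{s_j}$, and let $\beta(s)$ be the expectation of $1.1^S$ on the event that its labels exceed $-R$. We show by induction that $\beta(s)\le\alpha(16s)$.

Each $(-R+s)$-subtree contributes a factor at most $\alpha(2s)$. This is the induction hypothesis, and is immediate at the finest scale. By (3),
$$\beta(s)\le\alpha(9s)+0.1(1-\alpha(4s))\le1-\frac2{82s^2}+\frac{0.2}{16s^2}\le\alpha(16s).$$
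Thus $\beta\le1$, and Markov's inequality bounds the remaining conditional probability by $1.1^{-k_0N/200}$. This proves (5).

**Step 2: volumes.** Let $V_R$ be the total number of edges in the $(-R)$-subtrees. We claim
$$\Pi(V_R>v,\ \min\ell>-R-r)\le CrR^{-3}(r^4/v)^{3/2}. \tag{6}$$
The bracket in (2) is even in $\theta$ and equals $\alpha(r)(1+\frac23\theta^2)+O_r(\theta^4)$. Hence $f_r'(0)=0$. Uniformly in $r$, the function $f_r$ is analytic with $|f_r-\alpha(r)|\le C|w|$ on a disc $|w|\le\delta r^{-2}$. After decreasing $\delta$, we have $|f_r|\le\alpha(2r)$ there.

Put $G(w)=F_R(f_r(w))=\Pi[\zeta^{V_R};\min\ell>-R-r]$. Since $F_R$ has nonnegative coefficients, (3) gives $|G-\alpha(R)|\le\alpha(R+2r)-\alpha(R)\le CrR^{-3}$ on the disc. Cauchy's estimates give
$$G(w)=G(0)+bw^2+O(rR^{-3}r^6|w|^3),\qquad|b|\le CrR^{-3}r^4.$$
For $v\ge Cr^4$, take the second difference of the generating function at $1,\zeta,\zeta^2$, where $\zeta=1-1/v$. It bounds $\Pi[(1-\zeta^{V_R})^2;\min\ell>-R-r]$ by the right side of (6), which proves the claim. For smaller $v$, use the bound $\alpha(R+r)-\alpha(R)$.

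**Step 3: fixed size.** If an event $\mathcal B$ depends only on the sequence of $(-L)$-subtrees, then for $1\le k\le n$,
$$\mathbb P(T_n\in\mathcal B)\le Cn^{3/2}k^{-1}\Pi(\mathcal B)+C_\beta(k^{1/4}/L)^\beta. \tag{7}$$
To see this, delete the edges traversed twice in the first $2k$ contour steps. The $(-L)$-subtrees are unchanged unless label $-L$ occurs during these steps. By (1) and Kolmogorov's criterion, the last term of (7) bounds that probability.

There are $b(k,j)=\frac{2j+1}{k+j+1}\binom{2k}{k+j}$ nonnegative paths from $0$ to $2j$ in $2k$ steps. The ratio $\binom{2k}{k+j}/\binom{2k}k$ increases in $k$, so $4^{-k}b(k,j)\le C4^{-k'}b(k',j)$ for $k\le k'\le2k$. Therefore the law of the pruned tree is at most $C$ times that of $T_{n+k'-k}$ pruned after $2k'$ steps. Averaging over $k'$ gives (7).

**Step 4: all points.** Put $L=\lfloor\eta n^{1/4}/8\rfloor$, $\rho=s_N/8$ and $r=2s_N$. Let $\mathcal B$ be the event that $\ell_*\le-4L$ and at least one of the following holds.

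- For the multiple $R$ of $\rho$ with $-R\le\ell_*<-R+\rho$, more than $N/100$ indices are bad.
- For the multiple $R$ of $r$ with $\ell_*+2r\le-R<\ell_*+3r$, we have $V_R>\frac14n8^{-6N/5}$.

For $N$ large in terms of $\eta$, this event depends only on the $(-L)$-subtrees. Summing (5) and (6) over $R$ gives $\Pi(\mathcal B)\le Cn^{-1/2}8^{-4.2N}$. Then (7), with $k=\lceil8^{-N/100}n\rceil$ and $\beta$ large, gives $\mathbb P(T_n\in\mathcal B)\le C8^{-4.19N}$.

Suppose $(x,y)$ violates (a) or (b) at $N$. Choose any $x_*$ within distance $\rho$ of $x$, and any root edge within distance $\eta n^{1/4}/4$ of $y$. By (4), the resulting tree lies in $\mathcal B$. For (a), this follows from
$$H_y(x,s_j)\subset\{m\le-R+2s_j\},\qquad H_y(x,4s_j)^c\subset\{m\ge-R+3s_j\}.$$
For (b), every edge meeting the hull is drawn from one of the at most $2V_R$ corners with $m<-R$.

By (1), the rescaled labels have tight Hölder constants for the exponent $1/4.01$. So, outside an event of arbitrarily small probability, for all $N$ the choices above form a fraction at least $C^{-1}8^{-4.01N}$ of all choices of point and root. Off that event, a violation at $N$ therefore has probability at most $C8^{-0.18N}$. This is summable. ∎

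Let $\Theta(Q,s)$ be the maximum of $\operatorname{Cap}(A,B)$ over sets with $d(A,B)\ge s$.

**Lemma 3.** *Suppose $\sup_sq(s)=\infty$. Then there are $\delta>0$, a sequence of integers $n\to\infty$ and numbers $q_n\to\infty$ such that $q(s)\le q_n$ for $s\le\delta n^{1/4}$, and*
$$\mathbb P\big(\Theta(Q_n,\delta n^{1/4})\ge q_n/2\big)\ge\delta.$$

*Proof.* Take $s\to\infty$ along records of $q$, and set $R=9s$. By (3),
$$\Pi[\alpha(2s)^{Y_s}-\alpha(s)^{Y_s}]=\alpha(3s)-\alpha(2s)\asymp s^{-2}.$$
Also $\Pi(Y_s>0)\le2s^{-2}$, and the integrand is small unless $Y_s\asymp s^2$. Hence $Y_s/s^2\in[1/C,C]$ with probability at least $s^{-2}/C$.

Given $Y_s$, the variable $\nu_s$ is binomial with success probability $1-\alpha(4s)\asymp s^{-2}$. So $\Pi(\nu_s=k)\ge s^{-2}/C$ for each $k\le k_0$. Since $\mathcal C_s\le\Theta(Q,s)$, the definition of $q$ gives
$$\Pi(\Theta(Q,s)>q(s)/2,\ \min\ell\le-s)\ge s^{-2}/C.$$
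By (1), trees reaching $-s$ whose size is outside $[\varepsilon s^4,s^4/\varepsilon]$ have total probability at most $C\sqrt\varepsilon s^{-2}$. For small fixed $\varepsilon$, some $n$ in this interval therefore works, with $q_n=q(s)$. ∎

## 4. Limits of the energy

Fix a sequence of integers $n\to\infty$ and numbers $q_n\ge1$ that are *admissible*, meaning that $q(s)\le Cq_n$ for all $s\le n^{1/4}/C$. Put
$$\mathcal E_n(u,v;\chi)=q_n^{-1}\sum_e\chi(e)\nabla_eu\,\nabla_ev,$$
where $\chi$ is evaluated at the image of a vertex of $e$. We omit $v$ when $v=u$, and omit $\chi$ when $\chi=1$.

Let $(O_k)$ be a countable base of $C[0,1]$. For a labelled tree $T$, define $\xi_n^c(T)\in[0,\infty]^{\mathbb N}$ as follows. Its $k$th coordinate is the infimum of $E^c(u)/q_n$ over $u$ whose values along the contour, interpolated and parametrized by $[0,1]$, lie in $O_k$.

If such vectors converge to $\xi$, then $\Phi_\xi(g)=\sup\{\xi_k:g\in O_k\}$ is the Γ-limit of the energies. That is, every sequence converging to $g$ has lower limit of energies at least $\Phi_\xi(g)$, and some *recovery sequence* attains this value.

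Pass to a subsequence and apply Skorokhod's theorem. We may then assume almost sure convergence in (A), of $\xi_n^c(T_n)$ to $\xi^c$, and of $N_n(1/k)$ for every $k$. Given $\omega$, the pair $(p,h)$ remains independent of $(\xi^0,\xi^1)$, since its conditional law does not depend on $n$. We include $p$, $h$, the kernel $z\mapsto\mathbf P_z$ and $(\Lambda_k)$ in this representation. Their $n$th copies converge, so we may define $\varphi_n$ using the limiting copy.

We identify vertices with their images in $\mathbb S$. Edges have vanishing diameter. Every continuous path can be followed within $o(1)$ by a path of $Q_n$, and hence, by going around faces, by a path of either $G^c$.

Write $u_n\to f$ for $\max|u_n-f\circ\varphi_n|\to0$. The Γ-limit for this convergence is $\mathcal E^c(f)=\Phi_{\xi^c}(f\circ p)$. The vertex $x_*$ causes no problem, because its optimal value is an average of neighbouring values.

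**Lemma 4.** *There is a deterministic $C_0$ such that, for each colour and each $1$-Lipschitz $f$ on $\mathbb S$, some $u_n\to f$ satisfy $\limsup\mathcal E_n(u_n;\chi)\le C_0\int\chi$ for all continuous $\chi\ge0$.*

*Proof.* Fix a large $N$, and then take $n$ large. For $z\in\mathbb S$, choose $x$ near $z$ and $y$ near its antipode. Some $j\in[N/2,N]$ satisfies both Lemma 1 and Proposition 2(a).

After rescaling, $s_j$ and $4s_j$ lie in $[8^{-j-1},5\cdot8^{-j}]$. Approximating paths, we see that $H_y(x,s_j)$ contains the vertices of $B(z,\rho)$ and that $H_y(x,4s_j)\subset B(z,2K\rho)$. Rename $2K$ as $K$. We obtain a function $\psi_z$ equal to $1$ on $B(z,\rho)$ and to $0$ outside $B(z,K\rho)$, with $\mathcal E_n(\psi_z)\le C$. For fixed $N$ the radii $\rho$ are bounded below, and they are at most some $\varepsilon_N\to0$.

By Vitali's lemma, finitely many of these caps $B(z_i,\rho_i)$ cover $\mathbb S$ with the caps $B(z_i,\rho_i/5)$ disjoint. Give each edge the length
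$$l(e)=3K\max_i\rho_i|\nabla_e\psi_i|.$$
A path started in $B(z_i,\rho_i)$ and stopped on leaving $B(z_i,K\rho_i)$ has $l$-length at least $3K\rho_i$, which exceeds its displacement. Cutting an arbitrary path into such pieces shows that $d_l(x,x')\ge\operatorname{dist}(x,x')-2K\varepsilon_N$.

Thus $u(x)=\min_{x'}(f(x')+d_l(x',x))$ is within $2K\varepsilon_N$ of $f$. Since $|\nabla_eu|\le l(e)$,
$$\mathcal E_n(u;\chi)\le C\sum_i\rho_i^2\sup_{B(z_i,2K\rho_i)}\chi\le C_0\int\chi+o_N(1).$$
Now let $N\to\infty$ slowly with $n$. ∎

**Lemma 5.** *There is a measurable field $a^c$ of symmetric matrices on $\mathbb C$, with $0\le a^c\le C$ for a deterministic $C$, such that $\mathcal E^c(f)=\int\nabla f\cdot a^c\nabla f$ for smooth $f$. Moreover, if $\chi\ge0$ is smooth, and near $\operatorname{supp}\chi$ we have $u_n\to f$ with bounded energy, then*
$$\liminf\mathcal E_n(u_n;\chi)\ge\int\chi\,\nabla f\cdot a^c\nabla f. \tag{8}$$

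*Proof.* Let $W_n=(W_n^1,W_n^2,W_n^3)$ be recovery sequences for the coordinates of $\mathbb S\subset\mathbb R^3$. Call $w_n$ *null* if $w_n\to0$ with bounded energy. Comparing $W_n^i$ with $W_n^i+tw_n$ shows that $\mathcal E_n(W_n^i,w_n)\to0$.

Extend smooth functions to $\mathbb R^3$, and apply this to $\chi(W_n)w_n$. The product rule gives $\mathcal E_n(W_n^i,w_n;\chi)\to0$ whenever $w_n$ is null near $\operatorname{supp}\chi$.

For $f_n=f(W_n)$ we have $\nabla_ef_n=\sum_i(\partial_if+o(1))\nabla_eW_n^i$, uniformly in $e$. So $\mathcal E_n(f_n,w_n;\chi)\to0$ as well. Taking $w_n=u_n-f_n$ gives
$$\mathcal E_n(u_n;\chi)\ge\mathcal E_n(f_n;\chi)-o(1).$$

Along a further subsequence, the measures $\mathcal E_n(W_n^i,W_n^j;\cdot)$ converge to measures $\nu^{ij}$, and $\mathcal E_n(f_n;\chi)\to\sum_{i,j}\int\chi\,\partial_if\,\partial_jf\,d\nu^{ij}$. By Lemma 4 and the last display, the $\nu^{ij}$ have bounded densities. Taking $f=|x|^2$ and $u_n=1$ shows that the normal direction contributes nothing. Stereographic projection now gives $a^c$.

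Finally, for real $\chi$ and $k\in\mathbb R^2$,
$$\mathcal E^c(\chi\cos(k\cdot z))+\mathcal E^c(\chi\sin(k\cdot z))=\mathcal E^c(\chi)+\int\chi^2\,k\cdot a^ck.$$
So $a^c|_U$ is measurably determined by $\mathcal E^c$ on $C_c^\infty(U)$. In particular, it does not depend on the further subsequence. ∎

## 5. The coefficient is a constant scalar

**Proposition 6.** *There is a deterministic $\sigma\ge0$ such that almost surely $a^0=a^1=\sigma\,\mathrm{Id}$ almost everywhere.*

We show that $a^c$ is a local function of the snake, and that the snake is a local function of the field. The second fact is a local form of the inversion studied in [AJKM]; we prove it directly.

A *tree interval* is an interval $I=[s,t]\subset(0,1)$, not containing $t_*$, whose distinct endpoints are identified in the tree of $\mathbf e$. Put $p_I=p(s+\cdot)$ and $\omega_I=\omega(s+\cdot)-\omega(s)$, both on $[0,t-s]$. "Almost every $I$" refers to the length measure $\operatorname{len}=\int db\sum_I\delta_I$, where the sum is over excursion intervals of $\mathbf e$ above $b$.

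By (B), going down $\gamma_s$ until it meets $\gamma_t$, and then up $\gamma_t$, traces an oriented Jordan curve $J_I$. In either tree, the images of $I$ and of its complementary arc meet exactly in the segment from $s$ to $t$. So their images under $p$ meet exactly in $J_I$. These images cover $\mathbb S$ and neither equals $J_I$, so they are the two closed Jordan domains. Let $U_I$ be the interior of $p(I)$. Then $\mu(U_I)=t-s$.

The domain $U_I$ lies on the same side of $J_I$ for every $I$. To see this, regard the time circle as the equator of a sphere, and extend $p$ over the two hemispheres through the two trees. Trees are contractible, so the degree of this map does not depend on the extension. We can choose the extension so that the two chords from $s$ to $t$ trace $J_I$ once, and the two discs they bound map into the two closed Jordan domains. The orientation of $J_I$ is therefore given by this degree.

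In this section we reflect the embedding, if necessary, so that $U_I$ lies to the left of $J_I$. This preserves the local absolute continuity in (C) and does not affect Proposition 6.

**Lemma 7.** *Consider two embedded Brownian spheres oriented in this way. Let $U$ be a disc containing none of $p(0),p'(0),x_*,x'_*$. Suppose that on $U$ we have $D=D'$ and $\mu=\mu'$, and that $D(x_*,\cdot)-D'(x'_*,\cdot)$ is constant. Then every tree interval $I$ with $p(I)\subset U$ has a twin $I'$ with $p'_{I'}=p_I$ and $\omega'_{I'}=\omega_I$.*

*Proof.* The two halves of $J_I$ are initial segments of distinct geodesics to $x'_*$. By (B), they come from two times identified by $\mathbf e'$. These times bound an interval $I'$ whose image is the side of $J_I$ not containing $p'(0)$. Thus $p'(I')=p(I)$, and the two boundaries have the same orientation.

The same applies to every tree interval inside $I$. This correspondence preserves lengths, inclusion and disjointness of interiors. It also preserves the property of sharing a left endpoint, which means that the left geodesics initially agree.

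It preserves order as well. If $I_1$ precedes $I_2$, there are $\mathbf e$-equivalent times $t_1<t_2<t_3$ in $I$ with $I_1\subset[t_1,t_2]$ and $I_2\subset[t_2,t_3]$. The twins of $[t_1,t_2]$ and $[t_1,t_3]$ share their left endpoint, so $I'_1$ precedes $I'_2$.

Almost every time lies in arbitrarily short tree intervals. So the offset of $I_1$ in $I$ is the $\mu$-measure of the union of the images of the tree intervals in $I$ that precede it. Twins therefore have equal offsets. By continuity, $p'_{I'}=p_I$ and the label increments agree.

Ancestral lines correspond too. Along each of them, the labels form a Brownian path indexed by height. Its duration can be read from the unparametrized path, as a constant times the limit of $\varepsilon^2$ times the maximal number of successive increments of size $\varepsilon$. This holds simultaneously on all segments of the lines to rational times. Hence the height increments agree. ∎

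Let $\mathcal F=\sigma(\omega,p,h)$.

**Lemma 8.** *Almost surely, for almost every pair of disjoint tree intervals, the restrictions of $a^c$ to $U_{I_1}$ and $U_{I_2}$ are independent given $\mathcal F$. Moreover, there is a measurable function $\Psi$, the same for both colours, such that for almost every $I$ and all $f\in C_c^\infty(U_I)$,*
$$\mathbb E[\mathcal E^c(f)\mid\mathcal F]=\Psi(\omega_I,f\circ p_I).$$

*Proof.* Mark two edges of $T_n$, neither an ancestor of the other. Removing them leaves two descendant trees $\tau_1,\tau_2$, and a tree $\tau_0$ with two marked contour times. Give each marking weight $1/2n$, and restrict to $|\tau_i|\ge\varepsilon n$ for $i=0,1,2$.

At each height there are at most $1/\varepsilon$ candidate edges, and the rescaled height of $T_n$ has bounded moments. So these finite measures converge, jointly with $(\omega_n,\xi_n^c(T_n))$, to the corresponding restriction of $\mathbb P\otimes\operatorname{len}\otimes\operatorname{len}$.

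Given their sizes, the three trees are independent and uniform, and the marked times are asymptotically independent and uniform. By Stirling's formula, $n^2$ times the weight of the sizes $(m_1,m_2)$ converges uniformly to a continuous function of $(m_1/n,m_2/n)$.

The parities of the root labels of $\tau_1,\tau_2$ are asymptotically independent fair coins, independent of $\tau_1,\tau_2$ and of the rescaled marked $\tau_0$. Indeed, resampling the increments on the last $\lfloor\log n\rfloor$ edges of their ancestral lines randomizes these parities, and changes labels by only $O(\log n)$.

Let $\tau$ be a uniform labelled tree of uniform size in $\{1,\dots,n\}$, and let $c'$ be an independent fair coin. Let $\mathcal K$ be a subsequential limit law of the pair formed by the snake of $\tau$, scaled as $T_n$ is, and $\xi_n^{c'}(\tau)$. Take joint limits $\xi_1,\xi_2$ of the vectors of $\tau_1,\tau_2$, for the colours that correspond to $c$. By the last two paragraphs, given $(\omega,I_1,I_2)$, these are independent with laws $\mathcal K(\cdot\mid\omega_{I_i})$. Conditioning also on $(p,h)$ changes nothing.

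It remains to check that $\mathcal E^c(f)=\Phi_{\xi_i}(f\circ p_{I_i})$, with time rescaled, when $t_*\notin I_i$ and $f\in C_c^\infty(U_{I_i})$. A corner of $\tau_i$ has the same successor in $Q(\tau_i)$ and $Q_n$, unless it has no successor later in $\tau_i$. In that case, its successor in $Q(\tau_i)$ is a record minimum of the labels or the added vertex. Such corners and such records are within bounded $Q_n$-distance of the complement of $\tau_i$, so they approach $J_{I_i}$.

The two graphs thus agree away from $J_{I_i}$. Replace a sequence $u_n\to f$ by $\operatorname{sgn}(u_n)(|u_n|-\varepsilon_n)_+$, with $\varepsilon_n\to0$ slowly. This does not increase the energy, and makes $u_n$ vanish outside $\operatorname{supp}f$. So the two Γ-limits agree. Let $\varepsilon\to0$. ∎

*Proof of Proposition 6.* For almost every fixed $z$, almost surely $p^{-1}(z)$ is a single time, different from $0$ and $t_*$. Indeed, by (B), a point with two preimages emits two initially disjoint geodesics, which confluence in (C) excludes. Hence $z\in U_I$ for a positive-measure set of arbitrarily short $I$.

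By Lemma 8, the entries of $a^c(z)$ and $a^c(z')$ are uncorrelated given $\mathcal F$, for almost every $(z,z')$. So their integrals against test functions have zero conditional variance, and $a^c$ is $\mathcal F$-measurable. Define $a^c(z)$ as the limit of its averages over small discs. For almost every $z$, this limit exists almost surely.

Fix two such points $z,z'$, and orientation-preserving rigid motions $\iota,\iota'$ sending $0$ to them. Fix also $A,A'\in\mathcal F$ of positive probability. Under $\mathbb P(\cdot\mid A)$, the law of $h\circ\iota$ on the disc of radius $\varepsilon$ has a density with respect to the GFF. As $\varepsilon\downarrow0$, these densities form a backward martingale. It tends to $1$ in $L^1$, because the germ σ-field of the GFF at a point is trivial. We can therefore couple $\mathbb P(\cdot\mid A)$ and $\mathbb P(\cdot\mid A')$ so that, with positive probability, $h\circ\iota=h'\circ\iota'$ near $0$.

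On this event, in these coordinates, the metrics and measures agree near $0$. By confluence, all geodesics from a smaller disc to $x_*$ or to $x'_*$ pass through one common point. So Lemma 7 applies. The twin correspondence preserves length measure, and Lemma 8 shows that $a^c$ and $a'^{\,c'}$ agree near $0$, for any colours $c,c'$.

Take $A$ and $A'$ to be the events that the two matrices at $0$ lie in given open sets. It follows that both matrices are deterministic and equal. Since the points, rotations and colours were arbitrary, the common value is $\sigma\,\mathrm{Id}$. ∎

## 6. Duality

We first extend (8) to continuous $f\in H^1$. Choose smooth $f_k\to f$, uniformly and in $H^1$. Lower semicontinuity gives $\mathcal E^c\le\sigma\mathcal D$ on $H^1\cap C(\mathbb S)$. Add a recovery sequence for $f_k-f$ to $u_n$, apply (8), and use the triangle inequality. This yields
$$\liminf\mathcal E_n(u_n;\chi)\ge\sigma\int\chi|\nabla f|^2. \tag{9}$$
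Thus $\mathcal E^c=\sigma\mathcal D$ on $H^1\cap C(\mathbb S)$. For recovery sequences, (9) holds as a limit with equality: take $0\le\chi\le1$ and apply it also to $1-\chi$.

**Level cycles.** Let $A,B$ be connected subsets of $G^c$, with $u>t$ on $A$ and $u<t$ on $B$. Let $A_0$ be the component of $\{u>t\}$ containing $A$, and let $B_0$ be the component of its complement containing $B$. Both $B_0$ and its complement are connected. So the edges leaving $B_0$ are dual to a simple cycle $\Gamma_t$ of $G^{1-c}$. These edges all cross level $t$, and every $Q$-path from $A$ to $B$ meets $\Gamma_t$.

For a bounded set $I$ of levels, put $u_I=\int_{-\infty}^u\mathbf 1_I$. Suppose that a function $\psi$ on $G^{1-c}$ has total variation at least $1$ along $\Gamma_t$ for almost every $t\in I$. Integrating in $t$ gives
$$|I|\le\sum_e|\nabla_eu_I||\nabla_e\psi|. \tag{10}$$

**Lemma 9.** *Let $u_n$ be defined on $G^c$ in an open set $U$, with $q_n\sum(\nabla_eu_n)^2$ bounded on compact subsets of $U$.*

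*(i) Suppose that, locally uniformly in $v$, each vertex $v$ starts two paths of diameter bounded below, one in $\{u_n\ge u_n(v)\}$ and one in $\{u_n\le u_n(v)\}$. This holds for harmonic functions, by the maximum principle. Then $u_n$ is asymptotically equicontinuous on compact sets. If $\sigma=0$, its limits are locally constant.*

*(ii) Every continuous locally uniform limit $u$ of $u_n$ belongs to $H^1_{\rm loc}(U)$.*

*Proof.* (i) For $v,v'\in B(z,\rho)$ with $u_n(v)>u_n(v')$, take such paths $A,B$ up to their exits from a small cap $B(z,R)$, where $R>4\rho$. Each level cycle between them meets a path joining their starting points in $B(z,2\rho)$. It also meets a path joining their endpoints outside $B(z,0.9R)$.

Apply (10) and Cauchy–Schwarz, with $\psi$ a truncated recovery sequence for a logarithmic cutoff. This gives
$$(u_n(v)-u_n(v'))^2\le\Big(\frac{C\sigma}{\log(R/\rho)}+o(1)\Big)\,q_n\sum_{e\subset B(z,R)}(\nabla_eu_n)^2 .$$

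(ii) Pass to a subsequence along which the measures $q_n\sum_e(\nabla_eu_n)^2\delta_e$ converge locally to a measure $\nu$. In a chart, take a square grid of mesh $\delta$. For a square $S$, let $t_S$ be the supremum of those $t$ for which $\{u>t\}$ crosses $S$ horizontally. For $t>t_S$, the set $\{u<t\}$ crosses $S$ vertically.

Two paths of diameter at least $\delta$ in adjacent squares can be joined by two curves that stay within distance $C\delta$ of the squares and are at least $\delta/C$ apart. The argument of (i), with a cutoff separating these two curves, gives $(t_S-t_{S'})^2\le C\nu(CS)$ for adjacent $S,S'$. Here $CS$ is the dilated square.

After summing, we see that piecewise affine interpolations of $(t_S)$ are bounded in $H^1_{\rm loc}$. They converge to $u$, since $\min_Su\le t_S\le\max_Su$. ∎

**Proposition 10.** *We have $\sup_sq(s)<\infty$. For the admissible choice $q_n=1$, we have $\sigma=1$.*

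*Proof.* Take two disjoint closed caps. After a Möbius map, the annulus between them is $\mathbb A=\{1<|z|<e^b\}$. In each cap, take as a *plate* the component of the induced subgraph of $G^c$ that contains the vertices near the centre. It eventually contains all colour-$c$ vertices in any compact subset of the interior. Let $g_n$ be the harmonic function with values $0$ and $1$ on the plates, and put $\kappa_n=E(g_n)$. Recovery sequences give $\limsup\kappa_n/q_n\le2\pi\sigma/b$.

**The conjugate function.** Suppose that $\kappa_n/q_n$ is bounded below along a subsequence. Rotate $\nabla g_n/\kappa_n$ to a $1$-form on the dual graph. Its sum along a simple cycle crossing no plate edge is $\pm1$ if the cycle separates the plates, and $0$ otherwise. So it has an $\mathbb R/\mathbb Z$-valued primitive $\theta_n$ on $\mathbb A$.

On small discs, $\theta_n$ has real harmonic lifts, of energy at most $1/\kappa_n$. By Lemma 9, along a further subsequence, $\theta_n\to\theta$ locally uniformly, the limit is locally $H^1$, and the increments along edges tend locally uniformly to zero.

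There are dual cycles separating the plates inside any fixed concentric subannulus: take level cycles of a radial function. The sum of increments along any such cycle is $\pm1$. For large $n$, this sum also equals the degree of $\theta$ times the winding number of the cycle. So both are $\pm1$. Integrating over circles gives $\int_{\mathbb A}|\nabla\theta|^2\ge b/2\pi$. By (9) and a partition of unity,
$$\frac{\sigma b}{2\pi}\le\liminf\frac1{q_n\kappa_n}. \tag{11}$$

**Boundedness.** If $q$ is unbounded, use the admissible sequence from Lemma 3. Then $\kappa_n/q_n\to0$. For $\sigma=0$ this follows from the upper bound above, and for $\sigma>0$ from (11), since $q_n\to\infty$.

Sets $A,B$ with $d(A,B)\ge\delta n^{1/4}$ are at spherical distance bounded below. Cover $\mathbb S$ by finitely many much smaller caps, and take the maximum of the potentials surrounding those caps that meet $A$. Doing this for both colours shows that $\Theta(Q_n,\delta n^{1/4})/q_n\to0$ almost surely. This contradicts Lemma 3.

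**The upper bound on $\sigma$.** Now take $q_n=1$. The functions $g_n$ satisfy the hypothesis of Lemma 9(i) on all of $\mathbb S$. Their limits are continuous, and equal $0$ and $1$ on the two caps. Thus $\sigma>0$, and (9) gives $\kappa_n\to2\pi\sigma/b$. Then (11) gives $\sigma\le1$.

**The lower bound on $\sigma$.** Fix $I=[t_1,t_2]\subset(0,b)$. Let $u_n$ be a recovery sequence on $G^c$ for a smooth nondecreasing radial function equal to $\log|z|$ on $\mathbb A$. Let $\psi_n$ be a complex-valued recovery sequence on $G^{1-c}$ for a smooth function equal to $z/|z|$ on $\mathbb A$.

The level cycles of $u_n$ for $t\in I$ separate the plates, so they have winding number $\pm1$. Hence $\psi_n$ has variation at least $2\pi-o(1)$ along each of them. On $\{\log|z|\in I\}$, both sequences have limiting energy $2\pi\sigma|I|$. So (10) gives $2\pi|I|\le2\pi\sigma|I|$. ∎

## 7. Proof of the theorem

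Take $q_n=1$. Every sequence of integers has a subsequence as in §4, so it suffices to prove almost sure convergence there. Let $E$ be the energy of $M_n$. The operator $\mathcal L_n=n(P_n-I)$ satisfies $-\langle u,\mathcal L_nu\rangle_{\pi_n}=\frac12E(u)$.

**Lemma 11.** *Let $\tau_{z,r}$ be the exit time of the walk from $B(z,r)$. Then*
$$\lim_{r\to0}\limsup_n\sup_{z,x}n^{-1}\mathbf E_x\tau_{z,r}=0.$$

*Proof.* Let $g$ be the voltage of the unit current from $x$ to the grounded complement of the cap. Then
$$\mathbf E_x\tau_{z,r}=\int_0^{g(x)}\deg\{g>t\}\,dt.$$
For $I\subset(0,g(x))$ we have $E(g_I)\le\sum_e\nabla_eg_I\nabla_eg=|I|$. So whenever (10) applies, it gives
$$|I|\le E(\psi). \tag{12}$$

Choose a vertex $y$ of $M_n$ near the antipode of $z$, and a $Q_n$-geodesic $\gamma$ from $x$ to $y$. The set $\{g>t\}$ is connected. Let $\Gamma_t$ be the level cycle separating it from $y$, and let $a_t$ be the first vertex of $\gamma$ on $\Gamma_t$.

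Let $N^*$ be the largest $N$ with $s_{\lceil1.1N\rceil}\ge64$. Let $N(t)$ be the largest $N\le N^*$ with $\Gamma_t\subset H_y(a_t,s_N)$. For large $n$ we have $N(t)\ge N_0(r)$, where $N_0(r)\to\infty$ as $r\to0$. Every path from $\{g>t\}$ to $y$ meets $\Gamma_t$, so $\{g>t\}\subset H_y(a_t,s_{N(t)})$. By Proposition 2(b),
$$\deg\{g>t\}\le n8^{-1.2N(t)}.$$

We claim that $|\{t:N(t)=N\}|\le C8^{1.1N}$, where $C$ may be random. For $N=N^*$, this follows from $g(x)\le\operatorname{diam}M_n\le Cn^{1/4}$.

For $N<N^*$, put $N'=\lceil1.1N\rceil$, and cover $\gamma$ by $C8^{N'}$ balls of radius $s_{N'}$. Let $v$ be the centre of one that contains some $a_t$. Proposition 2(a) provides $j\in[N+2,N']$ and a function $\psi$ of energy at most $\sup q$, equal to $1$ on that ball and to $0$ outside $H_y(v,4s_j)$.

If $a_t$ lies in the ball, then $H_y(v,4s_j)\subset H_y(a_t,s_{N+1})$. If also $N(t)=N$, the cycle $\Gamma_t$ leaves this set, so $\psi$ varies by at least $1$ along it. By (12), these levels $t$ have measure at most $\sup q$. Summing over the balls proves the claim.

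Hence $n^{-1}\mathbf E_x\tau_{z,r}\le C\sum_{N\ge N_0(r)}8^{-N/10}$. ∎

**Compactness.** Suppose $u_n$ and $\mathcal L_nu_n$ are uniformly bounded. Then $E(u_n)$ is bounded. By Lemma 11, $u_n$ is uniformly close to its harmonic replacement in a small cap. That replacement has no larger energy, so Lemma 9(i) applies to it. Thus $u_n$ has uniformly convergent subsequences. By Lemma 9(ii), their limits lie in $H^1\cap C(\mathbb S)$.

**Part 1.** For continuous $f$, put $u_n=(1-\mathcal L_n)^{-1}(f\circ\varphi_n)$. This function minimizes $\frac12E(u)+\int(u^2-2fu)\,d\pi_n$, and compactness applies to it. By (9) and recovery sequences, any limit $u$ minimizes
$$\tfrac12\mathcal D(u)+\int(u^2-2fu)\,d\mu$$
over $H^1\cap C(\mathbb S)$. Hence $u=(1-\mathcal L)^{-1}f$, where $\mathcal L$ is the generator of LBM.

So every $u$ in the Feller domain of $\mathcal L$ admits $u_n\to u$ with $\mathcal L_nu_n\to\mathcal Lu$, both uniformly. By [EK, Theorems 1.6.5 and 4.2.12], this implies convergence of the rescaled walks from any convergent sequence of starting points. Compactness of $\mathbb S$ and continuity of $z\mapsto\mathbf P_z$ give uniformity in the starting vertex.

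**Part 2.** Linear combinations of recovery sequences are recovery sequences, by the parallelogram law. The min–max principle then gives $\limsup n\lambda_k^n\le\Lambda_k$.

Compactness applies to eigenfunctions of $\mathcal L_n$ with bounded eigenvalue and supremum norm $1$. Their limits are nonzero and $\mu$ has full support, so their $L^2$ norms stay bounded below. Hence the first $k+1$ orthonormal eigenfunctions converge uniformly, along a subsequence, to an orthonormal family. Applying (9) on its span gives $\Lambda_k\le\liminf n\lambda_k^n$.

**Part 3.** Let $F\subset\mathbb C\setminus\{0\}$ be a compact annulus with $1$ in its interior, and let $I$ be the interval spanned by $g_n(F)$. For almost every $t\in I$, the sets $\{g_n>t\}$ and $\{g_n<t\}$ are connected. The cycle between them separates $x_n$ from $y_n$ and passes within $o(1)$ of $F$. So its diameter is bounded below.

The argument for (12), with $\psi$ a multiple of the dual coordinate sequence $W_n$, gives $|I|\le C$. The energy of $g_n$ on $F$ is at most $|I|$. By Lemma 9, along a subsequence, $g_n\to g$ and $\theta_n\to\theta$ locally uniformly on $\mathbb C\setminus\{0\}$. As in Proposition 10, $\theta$ has degree $\pm1$.

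Let $f_n$ be a recovery sequence for a function that agrees with $g$ near $\operatorname{supp}\chi$. Testing the harmonicity of $g_n$ against $\chi(W_n)(g_n-f_n)$ gives $\mathcal E_n(g_n,g_n-f_n;\chi)\to0$. With Cauchy–Schwarz and (9), this yields $\mathcal E_n(g_n;\chi)\to\int\chi|\nabla g|^2$.

Now apply (9) to $g_n$ plus multiples of a recovery sequence for a test function. The discrete cross term vanishes, so the limiting one does too, and $g$ is harmonic. The same arguments apply to local lifts of $\theta_n$. Since $g_n$ and $\theta_n$ have identical energy measures, $|\nabla g|=|\nabla\theta|$.

By the discrete maximum principle, $g$ is bounded above near $0$ and below near $\infty$. Bôcher's theorem gives $g=\beta\log|z|$, and $\beta>0$ because $\theta$ is not constant. The identity $\sum_e\nabla_e(g_n)_J\nabla_eg_n=|J|$ passes to the limit for bounded intervals $J$, and gives $2\pi\beta=1$.

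Finally, a map of degree $\pm1$ with $|\nabla\theta|=1/(2\pi|z|)$ and $\theta(1)=0$ equals $\pm\arg(z)/2\pi$. So $e^{2\pi(g_n+i\theta_n)}$ converges locally uniformly to $z$ or to $\bar z$. The maximum principle extends this convergence to neighbourhoods of $0$ and $\infty$ in the spherical metric. ∎
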